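\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\BP}{{\mathbf P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tT}{\tilde{T}}
\newcommand{\blambda}{{\boldsymbol\lambda}}
\newcommand{\balpha}{{\boldsymbol\alpha}}
\newcommand{\RH}{\mathop{\bf RH}\nolimits}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]

\begin{document}

\title[Zariski closures of isomonodromic deformations]
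{Zariski closures of isomonodromic deformations and Riemann-Hilbert correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonlinear version of Schlesinger's density theorem. For every solution of a logarithmic isomonodromy equation, with arbitrary genus, rank and local exponents, the values of the branches at a very general time are Zariski dense in the fiber of the Zariski closure of the solution. We then compare this closure with the Zariski closure of the monodromy orbit in the character variety. For unitary monodromy with generic exponents, the Riemann-Hilbert correspondence identifies the two, provided that the linearized equation has no unitary factor. In general it does not. We construct solutions of a Schlesinger equation whose transcendence degree is larger, and others whose transcendence degree is smaller, than the dimension of the orbit closure.
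\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be the base of an algebraic family of pointed curves and let $M\to T$ be the relative moduli space of stable parabolic connections with fixed local exponents. Inaba \cite{In} proved that the isomonodromic deformation is an algebraic differential equation on $M$ with the geometric Painlev\'e property. So a solution is a holomorphic map $y:\tT\to M$ from the universal covering of $T$. The Riemann-Hilbert correspondence $\RH$ sends $y$ to a point $\rho$ of the moduli space $R$ of representations, and the branches of $y$ to the orbit of $\rho$ under $\Gamma=\pi_1(T)$.

One wants to read off the nature of the function $y$ from this orbit. For a linear equation with regular singularities, this is done by Schlesinger's density theorem: the Zariski closure of a solution has as its fiber the Zariski closure of the monodromy orbit. For the isomonodromy equation there are three varieties to compare:
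\begin{enumerate}
\item[(a)] the fiber over $x\in T$ of the Zariski closure of $y(\tT)$ in $M$, whose dimension is the transcendence degree of $y$ for general $x$,
\item[(b)] the Zariski closure in $M_x$ of the set of values of the branches of $y$,
\item[(c)] the Zariski closure in $R$ of $\Gamma\rho$.
\end{enumerate}
Since $\RH$ is transcendental, (b) and (c) are taken in different Zariski topologies.

The comparison is known for finite orbits, which correspond to algebraic solutions. This is due to K.~Iwasaki \cite{Iw} for the sixth Painlev\'e equation and, under mild hypotheses, to G.~Cousin \cite{Co} and Cousin and V.~Heu \cite{CH} in higher rank and genus. S.~Cantat and F.~Loray \cite{CL} used the dynamics on $R$ to prove the irreducibility of the sixth Painlev\'e equation. D.~Litt \cite[\S6.4]{Li} has proposed that invariant subvarieties of $R$ should, under suitable hypotheses, be motivic; see also Y.~H.~J.~Lam \cite{La}. A motivic subvariety is in particular algebraic in both $R$ and $M_x$.

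We first prove that (a) and (b) agree at very general $x$, for every solution (Theorem \ref{density}). This expresses the regularity of the isomonodromy equation at the boundary of $T$. It does not follow from the Painlev\'e property, as the single-valued transcendental solutions of the first Painlev\'e equation show.

Next we prove that (c) agrees with them when $\rho$ is unitary, the exponents are generic and the linearized equation has no unitary factor (Theorem \ref{main}). The orbit closure is then algebraic in $M_x$ and hyper-K\"ahler, and it determines an algebraic subvariety of the moduli space of parabolic bundles. This is an analogue of S.~Filip's algebraicity theorem for orbit closures of translation surfaces \cite{Fi}.

Finally we show that neither of (a) and (c) contains the other in general (Theorem \ref{examples}). In particular the Zariski closure of a braid group orbit need not be motivic, even for an irreducible unitary representation. So the hypothesis on unitary factors cannot be dropped. We do not know whether Theorem \ref{main} has an extension to non-unitary monodromy.

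In section \ref{boundary} we expand an arbitrary solution at the boundary and prove Theorem \ref{density}. Such expansions go back to M.~Jimbo \cite{Ji} for generic monodromy; see also \cite{GL}. We obtain them without restriction from a coherent sheaf on a degenerating family of curves.

In section \ref{hodge} we study the volume of an invariant set of unitary representations as a function of time. The use of subharmonicity follows Griffiths \cite{Gr} and the work on the Kontsevich-Zorich cocycle in \cite{Fo}, \cite{AEM}. The relevance of the Hodge structure on the tangent spaces to the dynamics on character varieties is explained in \cite{Fi2}.

In sections \ref{derham} and \ref{betti} we show that the smallest analytic subset containing the orbit is algebraic, first in $M_x$ and then in $R$. This proves Theorem \ref{main}.

In section \ref{counter} we construct the examples. One rests on flat endomorphisms which are not morphisms of Hodge structures, as in the non-rigid abelian schemes of G.~Faltings \cite{Fa} and M.-H.~Saito \cite{Sa}. The other rests on flat vector subgroups of universal vector extensions (cf.\ \cite{BP}). Both come from a unitary summand in the cohomology of cyclic coverings (cf.\ \cite{CD}).

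\section{Main results}

Let $T$ be a smooth connected quasi-projective variety over $\C$ and let $(\cC,t_1,\ldots,t_n)$ be a family of smooth projective $n$-pointed curves of genus $g$ over $T$. Fix a rank $r$, exponents $\blambda=(\lambda^{(i)}_j)\in\C^{nr}$ with integral sum, and a generic weight $\balpha$. As in \cite{In} we assume $rn-2r-2>0$ if $g=0$, $n>1$ if $g=1$ and $n\geq1$ if $g\geq2$.

Let $M\to T$ be the moduli space of $\balpha$-stable parabolic connections with exponents $\blambda$. It is smooth and quasi-projective, and isomonodromy is an algebraic foliation on it with the geometric Painlev\'e property \cite[Theorems 2.1 and 2.3]{In}. Let $R$ be the affine moduli space of representations of the fundamental group of a punctured fiber with the corresponding local monodromy data. The group $\Gamma$ acts algebraically on $R$. For $s\in\tT$ we write $M_s$ for the fiber over the image of $s$, and $\RH_s:M_s\to R$ for the Riemann-Hilbert morphism.

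\begin{Definition}\rm
A \emph{solution} is a holomorphic map $y:\tT\to M$ over $T$ tangent to the foliation. Its \emph{branches} are the solutions $y\circ\gamma$ for $\gamma\in\Gamma$, and its \emph{monodromy} is the point $\rho=\RH_s(y(s))$, which does not depend on $s$. We denote by $Z(y)$ the Zariski closure of $y(\tT)$ in $M$ and by $W(\rho)$ the Zariski closure of $\Gamma\rho$ in $R$. We put
\[
 \trdeg y=\dim Z(y)-\dim T.
\]
\end{Definition}

The variety $Z(y)$ is irreducible, and $\trdeg y$ is the transcendence degree over $\C(T)$ of the field generated by the coordinates of $y$. ``Very general'' will mean outside a countable union of proper analytic subsets of $\tT$.

\begin{Theorem}\label{density}
Let $\blambda$ be arbitrary and let $y$ be any solution.
\begin{enumerate}
\item Every $\Gamma$-invariant element of the field generated over $\C(T)$ by the coordinates of all the branches of $y$ lies in $\C(T)$.
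\item For very general $s$, the set $\{y(\gamma s)\mid\gamma\in\Gamma\}$ is Zariski dense in $Z(y)_s$. In particular its Zariski closure has dimension $\trdeg y$.
\end{enumerate}
\end{Theorem}

We call $\blambda$ \emph{generic} if $\lambda^{(i)}_j-\lambda^{(i)}_k\notin\Z$ for $j\neq k$ and if, for $0<r'<r$, no sum formed by choosing $r'$ exponents at each $t_i$ is an integer. Rational exponents are allowed. For generic $\blambda$ all the representations are irreducible and $\RH_s$ is biholomorphic \cite[Theorem 2.2]{In}. If $\blambda$ is moreover real, the elementary transforms and permutations of \cite[\S3]{In} allow us to assume
\begin{equation}\label{normal}
 0\leq\lambda^{(i)}_0<\lambda^{(i)}_1<\cdots<\lambda^{(i)}_{r-1}<1 .
\end{equation}
We then denote by $\cN\to T$ the smooth projective moduli space of stable parabolic bundles with weights $\blambda$ and parabolic degree $0$.

\begin{Definition}\rm
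Assume that $\blambda$ is generic and satisfies (\ref{normal}), and that $\rho$ is unitary. Let $F_s(\rho)\subset T_\rho R$ be the space of infinitesimal deformations of $\RH_s^{-1}(\rho)$ which fix the underlying parabolic bundle. We call
\[
 U_\rho=\bigcap_{s\in\tT}F_s(\rho)
\]
the \emph{unitary factor} of the linearized equation at $\rho$.
\end{Definition}

Thus $U_\rho$ consists of the solutions of the linearized equation which move the bundle at no time.

\begin{Theorem}\label{main}
Assume that $\blambda$ is generic and satisfies (\ref{normal}). Let $y$ be a solution with unitary monodromy $\rho$ such that $U_\rho=0$. Then
\[
 \RH_s(Z(y)_s)=W(\rho)\quad\text{for every $s\in\tT$},
 \qquad \trdeg y=\dim W(\rho).
\]
Moreover the following hold for every $s$.
\begin{enumerate}
\item The smooth locus of $W(\rho)$ is a hyper-K\"ahler submanifold of $M_s$. In particular it is symplectic and $\trdeg y$ is even.
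\item The closure of the set of unitary smooth points of $W(\rho)$ with vanishing unitary factor is, under the Mehta-Seshadri correspondence, an algebraic subvariety of $\cN_s$ of dimension $\frac12\dim W(\rho)$. It is totally geodesic at its general points.
\end{enumerate}
\end{Theorem}

\begin{Remark}\rm
Suppose that the classifying map of $T$ to the moduli stack of pointed curves is smooth at $s$. By formula (\ref{KS}) below, $U_\rho=0$ if the pairing $\Tr(\varphi\psi)$ on the Higgs fields of the parabolic bundle of $y(s)$, with values in quadratic differentials, has no kernel. For $r=2$ it suffices that this bundle has no nonzero nilpotent Higgs field.
\end{Remark}

\begin{Theorem}\label{examples}
Let $T$ be the moduli space of five points on $\BP^1$ and let $r=25$. There is a generic rational $\blambda$ for which the following solutions exist.
\begin{enumerate}
\item A solution with unitary monodromy $\rho$ such that $\dim W(\rho)=8<\trdeg y$. The set $\RH_s^{-1}(W(\rho))$ is algebraic for no $s$.
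\item A solution such that $\trdeg y=2$ and $\dim W(\rho)=8$.
\end{enumerate}
\end{Theorem}

\section{Solutions at the boundary}\label{boundary}

Put $q=e^{2\pi i\tau}$. Let $\cE$ be the ring of series
\[
 F=\sum_{\mu\in\C,\ k\geq0}a_{\mu,k}\,\tau^ke^{2\pi i\mu\tau}
\]
with the following two properties. For each constant $c$, only finitely many nonzero terms have $\re\mu\leq c$. On each vertical strip, the series converges absolutely and locally uniformly for $\im\tau$ large.

Looking at the terms with smallest $\re\mu$ as $\tau\to i\infty$, we see that the function determines the series. So $\cE$ is an integral domain. If we substitute finite sums of terms with $\re\mu>0$ into a convergent power series, we obtain an element of $\cE$.

\begin{Lemma}\label{periodic}
Let $h(q)$ be meromorphic on a punctured disc. If $h(e^{2\pi i\tau})=F/G$ with $F,G\in\cE$ and $G\neq0$, then $h$ is meromorphic at $q=0$.
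\end{Lemma}

\begin{proof}
Let $c$ run over representatives of $\C/\Z$ and write $F=\sum_{c,k}\tau^ke^{2\pi ic\tau}F_{c,k}(q)$, and similarly for $G$. The $F_{c,k}$ and $G_{c,k}$ are convergent Laurent series with finite polar part. For every integer $m$ we have
\begin{align*}
 0&=F(\tau+m)G(\tau)-F(\tau)G(\tau+m)\\
 &=\sum_{c,k}e^{2\pi icm}(\tau+m)^ke^{2\pi ic\tau}(F_{c,k}G-FG_{c,k}).
\end{align*}
Only finitely many $(c,k)$ contribute to the coefficient of a given $e^{2\pi i\mu\tau}$. The functions $m\mapsto e^{2\pi icm}(\tau+m)^k$ on $\Z$ are linearly independent over $\C(\tau)$. So $F_{c,k}G=FG_{c,k}$ for all $c,k$. Choosing $G_{c,k}\neq0$, we get $h=F_{c,k}/G_{c,k}$.
\end{proof}

Assume for the moment that $T$ is a curve, and take a point at infinity of $T$. After a finite base change, the family has a projective semistable model $X$ over a disc $\Delta$ with coordinate $q$ centered at this point. We may assume that the sections $t_i$ are disjoint and avoid the nodes, and that each node has a chart $\{zw=q,\ |z|,|w|<1\}$. We take these charts disjoint from each other and from the $t_i$. The universal covering of $\Delta\setminus\{0\}$ is a half-plane $\mathbf H$ with coordinate $\tau$.

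\begin{Proposition}\label{expansion}
Let $y:\mathbf H\to M$ be a solution and let $f$ be a rational function on $M$ which is regular at some point of $y(\mathbf H)$. Then $f\circ y$ lies in the fraction field of $\cE$.
\end{Proposition}

\begin{proof}
The family $y$ is obtained from one of its members by extending the local system and keeping the germ at each $t_i$ constant in a local coordinate. Indeed this family carries an integrable logarithmic connection preserving the parabolic filtrations, which characterizes horizontal families \cite[proof of Proposition 8.1]{In}.

Let $X^\circ$ be the complement in $X$ of the sets $\{|z|,|w|\leq1/2\}$. After shrinking $\Delta$, it is topologically trivial over $\Delta$, together with its sections. So on $X^\circ\times_\Delta\mathbf H$ our family is the pull-back of a parabolic bundle $E^\circ$ on $X^\circ$ with an integrable logarithmic connection.

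Over the chart of a node, the pull-back to $\mathbf H$ has the homotopy type of a circle. There our flat bundle has a frame $e$ with $\nabla e=eA\,dz/z$ for a constant matrix $A$. The frame $e'=e\exp(-2\pi i\tau A)$ satisfies $\nabla e'=-e'A\,dw/w$. Hence $e$ descends to a frame of $E^\circ$ on $|z|>1/2$, and $e'$ descends to a frame of $E^\circ$ on $|w|>1/2$. Take an integer $m$ larger than the absolute values of the eigenvalues of $A$ and put
\[
 a=z^me,\quad b=w^me',\quad u=q^m\exp(-2\pi i\tau A),\quad u'=q^m\exp(2\pi i\tau A).
\]
Then $uu'=u'u=q^{2m}$, both $u$ and $u'$ commute with $A$, and
\begin{equation}\label{relations}
 z^{2m}b=au,\qquad w^{2m}a=bu'.
\end{equation}

Let $\cO\subset\cE$ be the image of the ring of convergent power series in $q$ and the entries of $u,u'$ for all the nodes. It is the local ring of an irreducible analytic germ $B$ over $\Delta$. The upper part of any vertical strip maps to $B$.

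On the chart of a node in $X_B=X\times_\Delta B$, consider the coherent sheaf with the $2r$ generators $a,b$ and the relations (\ref{relations}). Since $uu'=u'u=(zw)^{2m}$, it is free with basis $a$ where $z\neq0$ and free with basis $b$ where $w\neq0$. So it glues with the pull-back of $E^\circ$ to a coherent sheaf on $X_B$. The formulas
\[
 q\nabla a=a(A+m)\,w\,dz,\qquad q\nabla b=b(A-m)\,w\,dz
\]
are compatible with (\ref{relations}). They extend $q$ times the relative connection to a first order differential operator on this sheaf.

Now $X_B$ is projective over $B$. By relative GAGA \cite[Chapter VIII]{Ha}, coherent sheaves on it over the germ $B$, and their homomorphisms, are algebraic over $\cO$. This applies to our sheaf, to its parabolic filtrations, and to $q\nabla$, viewed as a homomorphism from the sheaf of relative $1$-jets. We obtain a parabolic connection over the fraction field of $\cO$ which specializes to $y(\tau)$ for general $\tau$ in the upper part of a strip. It is stable by the openness of stability. So it is a point of $M$ over the fraction field of $\cO$, and $f\circ y$ belongs to that field.
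\end{proof}

\noindent
{\bf Proof of Theorem \ref{density}.}
(1) An invariant element $h$ is a meromorphic function on the complex manifold $T$, given by a rational expression in finitely many branches. If $T$ is a curve, Proposition \ref{expansion} and Lemma \ref{periodic} show that $h$ is meromorphic at infinity, and so it is rational.

In general, take a finite \'etale map from a Zariski open subset of $T$ onto a Zariski open subset of an affine space. By the case of curves, the coefficients of the characteristic polynomial of $h$ are rational on almost every line parallel to a coordinate axis. By the theorem of Hurwitz and Weierstrass on separately rational functions, they are rational. So $h$ is algebraic and single-valued, that is, $h\in\C(T)$.

(2) Embed $M$ in $\BP^N\times T$ and fix a degree $e$. Normalize one homogeneous coordinate of $y$ to be $1$, and let $v$ be the vector of all monomials of degree $e$ in the coordinates. Let $V$ be the span of the vectors $v\circ\gamma$ over the field of meromorphic functions on $\tT$. It is stable under $\Gamma$, so by (1) the ratios of its Pl\"ucker coordinates lie in $\C(T)$. Hence the annihilator of $V$ has a basis $P_1,\ldots,P_l$ of forms of degree $e$ with coefficients in $\C(T)$. They vanish on $Z(y)$ wherever their coefficients are regular.

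For very general $s$, the forms $P_j(s)$ are defined and independent, and the vectors $v(\gamma s)$ span a space of dimension $\dim V$. Then every form of degree $e$ vanishing at all the points $y(\gamma s)$ is a combination of the $P_j(s)$, and so it vanishes on $Z(y)_s$. Since $e$ is arbitrary, (2) follows.
\hfill$\square$

\section{Hodge structure on the unitary locus}\label{hodge}

From here to the end of section \ref{betti} we keep the assumptions of Theorem \ref{main}. We identify $M_s$ with $R$ as a complex manifold, so that the solutions are the constant maps.

The unitary locus $K\subset R$ is a compact real analytic manifold. It is a union of components of the fixed locus of the antiholomorphic involution $\rho\mapsto\bar\rho^\vee$, and it carries the $\Gamma$-invariant symplectic form $\omega$. Forgetting the connection defines a morphism $p$ from a Zariski open subset of $M$ to $\cN$. We recall two standard facts.

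First, $p_s$ restricts to a real analytic diffeomorphism $K\to\cN_s$ \cite{MS}. Let $I_s$ be the induced complex structure on $K$. Its $(0,1)$-tangent space at $\xi\in K$ is $F_s(\xi)=\ker dp_s$. The metric $g_s=\omega(\cdot,I_s\cdot)$ is K\"ahler, and it is given by the $L^2$ norm of harmonic $1$-forms with values in $\mathrm{ad}\,\xi$ on the punctured curve \cite{Zu}. The family $(I_s,g_s)$ is $\Gamma$-equivariant.

Secondly, for fixed $\xi$ the subspaces $F_s(\xi)$ of $H=T_\xi K\otimes\C$ form a polarized variation of Hodge structure of weight one on $\tT$. The space $F_s(\xi)$ consists of the strongly parabolic Higgs fields and is the cotangent space of $\cN_s$. The derivative $\theta_v:F_s\to H/F_s$ in a direction $v$ is the cup product with the Kodaira-Spencer class $\kappa(v)$. Up to a constant factor,
\begin{equation}\label{KS}
 \omega(\theta_v\varphi,\psi)=\langle\kappa(v),\Tr(\varphi\psi)\rangle .
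\end{equation}
In particular $\theta_v$ is a holomorphic symmetric tensor on $\cN_s$ (cf.\ \cite{Hi}).

Fix $s_0\in\tT$ and write $g_0=g_{s_0}$. Put $Q(s)=e^{2\delta}$, where $\delta$ is the Teichm\"uller distance between the marked curves at $s_0$ and $s$. The letters $C,c$ will denote constants independent of $s$.

\begin{Lemma}\label{distortion}
We have $(CQ)^{-1}g_0\leq g_s\leq CQg_0$. The first covariant derivative of $g_s$ with respect to $g_0$ is bounded by $CQ^2$.
\end{Lemma}

\begin{proof}
Identify the two punctured curves by a diffeomorphism of dilatation at most $CQ$. It distorts the $L^2$ norms of $1$-forms by a factor at most $CQ^{1/2}$. On a small chart of $K$, choose a smooth family $A_\xi$ of flat unitary connections which is constant outside a compact core $\Sigma_0$ of the curve. This is possible because the local conjugacy classes are fixed. For a tangent vector $v$ put $a_v(\xi)=\partial_vA_\xi$. Then
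\[
 |v|_{g_s(\xi)}=\inf_f\|a_v(\xi)+d_{A_\xi}f\|_s ,
\]
where $f$ runs over the compactly supported skew-Hermitian endomorphisms. This gives the first assertion.

An almost minimizing $f$ satisfies $\|d_{A_\xi}f\|_{s_0}\leq CQ|v|$. Since $\xi$ is irreducible, the Poincar\'e inequality bounds the $L^2(\Sigma_0)$ norm of the traceless part $f_0$ by $CQ|v|$. Replacing $\xi$ by $\xi'$ changes the form by
\[
 a_v(\xi')-a_v(\xi)+[A_{\xi'}-A_\xi,f_0],
\]
whose norm at $s$ is at most $CQ^{3/2}|\xi-\xi'||v|$. This gives the second assertion.
\end{proof}

\begin{Lemma}\label{liouville}
Let $Y$ be a manifold with a smooth positive measure $\mu$. Let $f(s,\xi)\geq0$ be a smooth function on $\tT\times Y$ such that each $\log f(\cdot,\xi)$ is plurisubharmonic or identically $-\infty$. Assume that $V(s)=\int_Yf(s,\xi)\,d\mu$ is $\Gamma$-invariant and $V\leq CQ^c$. Then each $f(\cdot,\xi)$ is pluriharmonic.
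\end{Lemma}

\begin{proof}
We may assume $V\not\equiv0$. Then $\log V$ is plurisubharmonic on $T$. Restrict it to an algebraic curve. Holomorphic maps from the disc to the Teichm\"uller space do not increase distances \cite{Ro}. So near a puncture with local coordinate $q$ we have $\log V\leq C\log\log|q|^{-1}$. Hence $\log V$ extends subharmonically to the compactified curve and is constant on it. Thus $V$ is constant on $T$. Integrating the sub-mean value inequalities of the functions $f(\cdot,\xi)$ over $Y$, we see that they are all equalities.
\end{proof}

Let $A$ be the smallest closed complex analytic subset of $R$ containing $\Gamma\rho$. It is invariant under $\Gamma$ and under the antiholomorphic involution. By minimality, the points of $\Gamma\rho$ are smooth points of $A$, and every irreducible component contains one of them. Since $K$ is compact, $A$ has finitely many components. They are permuted transitively by $\Gamma$, so they have a common dimension $d$. We put
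\[
 Y_0=A_{\rm reg}\cap K,\qquad Y_1=\{\xi\in Y_0\mid U_\xi=0\}.
\]
The condition $U_\xi\neq0$ defines a closed real analytic subset of $K$. So $Y_0$ and $Y_1$ are $\Gamma$-invariant semianalytic submanifolds of real dimension $d$ containing $\rho$. In particular they have finite volume. Locally along them, $A$ is their complexification.

\begin{Proposition}\label{complex}
$Y_1$ is a complex submanifold of $(K,I_s)$ for every $s$.
\end{Proposition}

\begin{proof}
Fix $\xi\in Y_0$ and put $L=T_\xi Y_0$. The function $g\mapsto\log\det(g|_L)$ is convex on the symmetric space of inner products on $T_\xi K$. Indeed, let $B$ be $g$-symmetric and let $P$ be the $g$-orthogonal projection onto $L$. The second derivative along the geodesic $g(e^{tB}\cdot,\cdot)$ at $t=0$ is
\[
 \Tr(PB^2)-\Tr(PBPB)=\|(1-P)BP\|^2 .
\]
The map $s\mapsto g_s(\xi)$ is holomorphic into the Siegel space, which is K\"ahler and totally geodesic in this symmetric space. Its derivative in a direction $v$ is $B=I_s^{-1}\partial_vI_s=\pm\partial_{iv}I_s$. So
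\[
 \phi(s,\xi)=\tfrac12\log\bigl(\det(g_s|_L)/\det(g_0|_L)\bigr)
\]
is plurisubharmonic in $s$. Its Levi form vanishes exactly when all the $\partial_vI_s$ preserve $L$.

The integral of $e^\phi$ over $(Y_0,g_0)$ is the volume of $(Y_0,g_s)$, which is $\Gamma$-invariant. By Lemmas \ref{distortion} and \ref{liouville}, $e^\phi$ is pluriharmonic in $s$. So the Levi form of $\phi$ vanishes. Hence $L$ is preserved by the algebra $\cA$ generated by the $\partial_vI_s$ for all $s$ and $v$. Here we do not adjoin a unit.

We claim that $I_s\in\cA$ if $U_\xi=0$. The differences $I_s-I_{s'}$ lie in $\cA$, and so do $I_s\partial_vI_s$ and $(\partial_vI_s)I_s$. So $I_s\cA\subset\cA$ and $\cA I_s\subset\cA$. Since $\cA$ is stable under the adjoint for $\omega$, it is therefore stable under the adjoint for $g_s$. If $\cA$ kills a vector $u$, then $I_su$ is constant, so $u+iI_su\in U_\xi$ and $u=0$. A self-adjoint matrix algebra without common kernel contains the identity. Thus $I_s\in I_s\cA\subset\cA$, and $I_s$ preserves $L$.
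\end{proof}

We write $d=2k$. At $\xi\in Y_1$, the spaces $T_\xi A$ and $N_\xi=(T_\xi A)^{\perp_\omega}$ do not depend on $s$. By the proposition,
\begin{equation}\label{split}
 H=T_\xi A\oplus N_\xi
\end{equation}
is a decomposition of variations of Hodge structure.

\section{Algebraicity in the moduli space of connections}\label{derham}

Let $Y$ be the closure of $Y_1$ in $K$.

\begin{Proposition}\label{bundles}
For every $s$, $p_s(Y)$ is an algebraic subvariety of $\cN_s$ of pure dimension $k$.
\end{Proposition}

\begin{proof}
We use an argument of Diederich and Forn{\ae}ss \cite{DF}. Take a small coordinate polydisc $\Omega$ in $(K,I_s)$ on which $A\cap K$ is defined by equations $h_j(z,\bar z)=0$, with $h_j(z,\bar w)$ convergent on $\Omega\times\Omega$. Let $Y'$ be one of the finitely many connected components of $Y_1\cap\Omega$. As $Y'$ is complex, $h_j(z,\bar w)=0$ on $Y'\times Y'$. Put
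\begin{align*}
 V_1&=\{z\in\Omega\mid h_j(z,\bar w)=0\text{ for all $j$ and all }w\in Y'\},\\
 V_2&=\{w\in V_1\mid h_j(z,\bar w)=0\text{ for all $j$ and all }z\in V_1\}.
\end{align*}
Then $V_2$ is a closed complex analytic subset of $\Omega$ and $Y'\subset V_2\subset A\cap K$.

Let $V$ be an irreducible component of $V_2$ containing $Y'$. Since $\dim_\R(A\cap K)\leq2k$, we have $\dim V=k$. The singular locus of $A$ and the set $\{U_\xi\neq0\}$ cut out proper real analytic subsets of the connected manifold $V_{\rm reg}$. So $V\cap Y_1$ is dense in $V$, and $V\subset Y$. Hence $Y\cap\Omega$ is the finite union of these sets $V$. We conclude by Chow's theorem.
\end{proof}

\begin{Proposition}\label{ZA}
$Z(y)_s=A$ for every $s$.
\end{Proposition}

\begin{proof}
We first show that $A$ is algebraic in $M_{s_1}$ for very general $s_1$. Embed $\cN$ in a projective space over $T$ and take a countable dense subset $\{\xi_i\}$ of $Y$. The maps $s\mapsto p_s(\xi_i)$ are holomorphic. So, in each degree, the forms vanishing on $p_s(Y)$ make up a holomorphic vector bundle near a very general $s_1$. Pass to an affine chart around $p_{s_1}(\rho)$. By Proposition \ref{bundles} we obtain polynomials $P_j(s,\cdot)$ with coefficients holomorphic near $s_1$, which vanish on $p_s(Y)$ and whose differentials define its tangent space at the smooth point $p_s(\rho)$.

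For $z\in M_{s_1}$ let $z(s)$ be the solution through $z$. Since the foliation and $p$ are algebraic, the Taylor coefficients at $s_1$ of the functions
\[
 s\longmapsto P_j\bigl(s,p(z(s))\bigr)
\]
are regular functions of $z$ on a Zariski neighborhood of $\rho$. Let $B$ be the subscheme which they define. It contains the germ of $Y$ at $\rho$, and so it contains the germ of $A$.

If $v$ is in the Zariski tangent space of $B$ at $\rho$, then $dp_s(v)$ is tangent to $p_s(Y)$ for all $s$ near $s_1$. By (\ref{split}), the $N_\rho$-component of $v$ lies in $F_s(\rho)$ for these $s$, and then for all $s$ by analytic continuation. As $U_\rho=0$, we get $v\in T_\rho A$. Hence $B$ and $A$ have the same germ at $\rho$, and the component of $A$ through $\rho$ is algebraic in $M_{s_1}$. The same argument applies at each point of $\Gamma\rho$, and so to each component.

By Theorem \ref{density} we now have $Z(y)_s\subset A$ for very general $s$. Since $A$ is $\Gamma$-invariant, $A\times\tT$ descends to a closed analytic subset of $M$. It contains a dense subset of the irreducible variety $Z(y)$, so $Z(y)_s\subset A$ for all $s$. The opposite inclusion holds because $Z(y)_s$ is a closed analytic set containing $\Gamma\rho$.
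\end{proof}

\section{Algebraicity in the moduli space of representations}\label{betti}

\begin{Proposition}\label{geodesic}
$Y_1$ is totally geodesic in $(K,g_s)$ for every $s$.
\end{Proposition}

\begin{proof}
Let $\pi_s$ be the orthogonal projection of $T\cN_s|_{Y_1}$ onto $TY_1$ and put $\sigma_s=\bar\partial\pi_s$. Up to sign, $\sigma_s$ is the adjoint of the second fundamental form. Using (\ref{split}) and $\omega$, we regard its value at $\xi\in Y_1$ as an element
\[
 \sigma_s(\xi)\in(H/F_s)\otimes(F_s\cap N_\xi)\otimes(H/F_s).
\]
So $s\mapsto\sigma_s(\xi)$ is a section of a Hodge bundle of $H^{\otimes3}$.

\noindent
{\bf Step 1.} This section is holomorphic in $s$.

For $z\in A$ near $\xi$, let $P(z)$ be the projection of $T_zR$ onto $T_zA$ along its symplectic orthogonal. It preserves $\ker dp_s$ for $z\in Y_1$, and hence for all $z$ near $\xi$. So it induces an endomorphism of $p_s^*T\cN_s$ which is holomorphic in $(s,z)$ and restricts to $\pi_s$ on $Y_1$. The $(0,1)$-tangent vectors of $Y_1$ at $\xi$ are the vectors of $T_\xi A$ killed by $dp_s$. So $\sigma_s(\xi)$ is the derivative of this endomorphism along the fiber of $p_s$, which is holomorphic in $s$.

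\noindent
{\bf Step 2.} This section is killed by $\theta$.

Let $\eta$ be a local holomorphic conormal field of $Y_1$ in $\cN_s$. By (\ref{KS}) the field $\theta_v\eta$ is holomorphic, and by (\ref{split}) we have $\pi_s(\theta_v\eta)=0$. Applying $\bar\partial$, we get $\sigma_s(\theta_v\eta)=0$. Since $\theta_v$ is symmetric, this says that $\theta_v$ kills the middle factor of $\sigma_s(\xi)$. It acts by zero on the other two factors.

\noindent
{\bf Step 3.} This section vanishes.

Write the flat connection of $H^{\otimes3}$ as $D'+\bar\partial+\theta+\theta^*$. By Steps 1 and 2 and the curvature formula of Griffiths \cite{Gr}, $\log\|\sigma_s(\xi)\|$ is plurisubharmonic in $s$. The Levi form of $\|\sigma_s(\xi)\|^2$ is $\|D'\sigma\|^2+\|\theta^*\sigma\|^2$.

The function $V(s)=\int_{Y_1}\|\sigma_s\|^2\omega^k$ is $\Gamma$-invariant. The value $V(s_0)$ is finite. Indeed $\pi_{s_0}$ extends smoothly to a resolution of the Nash blow-up of the projective variety $p_{s_0}(Y)$, and the integrand is a constant multiple of $\Tr(\partial\pi_{s_0}\wedge\bar\partial\pi_{s_0})\wedge\omega^{k-1}$. Comparing the Levi-Civita connections by Lemma \ref{distortion}, we get $\|\sigma_s\|\leq CQ^c(1+\|\sigma_{s_0}\|)$.

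So Lemma \ref{liouville} applies and gives $D'\sigma=\theta^*\sigma=0$. Thus $\sigma_s(\xi)$ is a constant tensor which lies in $\overline{F_s}\otimes F_s\otimes\overline{F_s}$ for every $s$. Its contractions with linear forms in the outer factors lie in $U_\xi=0$. Hence $\sigma=0$.
\end{proof}

Now fix $s$. We use the following results of nonabelian Hodge theory \cite{Si}, \cite{Ko}, \cite{BB}. The manifold $R$ has a real analytic hyper-K\"ahler structure, one of whose complex structures is the given one. In another one, $I$, it is the moduli space of stable strongly parabolic Higgs bundles $(E,\Phi)$. The flat connection is the sum of a unitary connection and $\Phi+\Phi^*$. The space $(R,I)$ contains $T^*\cN_s$ as an open subset, with zero section $(K,g_s)$, and its holomorphic symplectic form $\Omega_I$ extends the canonical one. Scaling $\Phi$ is an action of $\C^\times$ under which $\Omega_I$ has weight one, and the unit circle acts by isometries. The function
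\[
 \mathsf e=\|\Phi\|_{L^2}^2
\]
is, up to a constant factor, a K\"ahler potential for the given complex structure of $R$ \cite{HKLR}. Finally, the Hitchin map, given by the coefficients $a_j$ of the characteristic polynomial of $\Phi$, is proper \cite{Yo}.

\begin{Proposition}\label{hk}
The tangent spaces of $A_{\rm reg}$ are quaternionic, and $A$ is invariant under $\C^\times$.
\end{Proposition}

\begin{proof}
By the theorem of Feix \cite{Fe} and Kaledin \cite{Ka}, the germ of a hyper-K\"ahler structure as above along the zero section is determined by $g_s$. Its twistor space has the following local description \cite{Fe}. Let $\kappa(z,w)$ be the complexification of a K\"ahler potential $\kappa(z,\bar z)$ of $g_s$. There are two charts, with coordinates $(z,\eta,\zeta)$ and $(w,\eta',\zeta^{-1})$. Up to normalizing constants they are glued by
\[
 \eta=\zeta\,\partial_z\kappa(z,w),\qquad \eta'=\zeta^{-1}\partial_w\kappa(z,w).
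\]
The twistor lines of the points of $K$ are those on which $z$ and $w=\bar z$ are constant.

By Proposition \ref{geodesic}, the orthogonal complement of $TY_1$ is a holomorphic subbundle. So near a point of $Y_1$ we can take coordinates $z=(z',z'')$ such that $Y_1=\{z''=0\}$ and $\partial/\partial z''$ is orthogonal to $Y_1$. Then $\partial_{z''}\kappa$ is holomorphic on $Y_1$. After adding a pluriharmonic function to $\kappa$, we may assume that it vanishes there. Hence the submanifolds
\[
 \{z''=\eta''=0\},\qquad\{w''=(\eta')''=0\}
\]
of the two charts both become $\{z''=w''=0\}$ on the overlap. They glue to the twistor space which the same construction attaches to $Y_1$. This embedding respects the projection to $\BP^1$, the real structure and the circle action.

We obtain a germ of a circle invariant hyper-K\"ahler submanifold of $R$ of complex dimension $d$ containing the germ of $Y_1$. Since $Y_1$ is totally real of dimension $d$, this germ is the complexification of $Y_1$, that is, the germ of $A$.

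Every component of $A$ meets $Y_1$ and has connected smooth locus. By real analyticity, $I$ preserves all the tangent spaces of $A_{\rm reg}$, and the generators of $\C^\times$ are tangent to $A_{\rm reg}$. A real analytic flow line which stays in $A$ for a short time stays there for all time. So $A$ is $\C^\times$-invariant.
\end{proof}

\begin{Proposition}\label{WA}
$A$ is an algebraic subvariety of $R$.
\end{Proposition}

\begin{proof}
Put $\ell=\sum_j(\int|a_j|^{2/j})^{1/2}$. This function is proper on $R$ and homogeneous of degree one under scaling. As the eigenvalues of $\Phi$ are pointwise bounded by its norm, we have $\ell\leq C\sqrt{\mathsf e}$. In particular $\mathsf e$ is proper.

On a quaternionic subspace of complex dimension $d=2k$, the forms $(dd^c\mathsf e)^d$ and $\Omega_I^k\wedge\overline{\Omega_I^k}$ are universal multiples of the Riemannian volume form. By Proposition \ref{hk}, the volume of $A\cap\{\ell\leq t\}$ is therefore $t^d$ times the finite volume of $A\cap\{\ell\leq1\}$. So
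\begin{equation}\label{growth}
 \int_{A\cap\{\mathsf e\leq t^2\}}(dd^c\mathsf e)^d\leq Ct^d .
\end{equation}

Embed $R$ in $\C^m$ by finitely many trace functions $f_i$ and put $u=\log(1+\sum|f_i|^2)$. The holonomy along a loop has norm at most $\exp(C\int|\Phi|)$, the integral being taken over the loop. Average over the parallel loops of an immersed annulus and use the Cauchy-Schwarz inequality. We obtain a constant $a>0$ such that
\[
 0\leq u\leq a(\sqrt{\mathsf e}+1).
\]
For $t\geq1$ put $v=a(\mathsf e-t^2)/t$. Then
\[
 \{\mathsf e<t^2\}\subset\{v<u\}\subset\{\mathsf e<4t^2\}.
\]
Both $u$ and $v$ are plurisubharmonic. The comparison principle for the Monge-Amp\`ere operator and (\ref{growth}) give
\[
 \int_{A\cap\{\mathsf e<t^2\}}(dd^cu)^d
 \leq\int_{A\cap\{v<u\}}(dd^cv)^d
 \leq C(a/t)^d(2t)^d .
\]
The right hand side does not depend on $t$. So $A$ is a closed analytic subset of $\C^m$ of pure dimension and of finite Fubini-Study volume. By Stoll's theorem \cite{St} such a set is algebraic.
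\end{proof}

\noindent
{\bf Proof of Theorem \ref{main}.}
We have $A\subset W(\rho)$ by definition, and Proposition \ref{WA} gives equality. The first assertion is now Proposition \ref{ZA}. Assertion (1) follows from Proposition \ref{hk}, and (2) from Propositions \ref{bundles} and \ref{geodesic}.
\hfill$\square$

\section{Solutions with a unitary factor}\label{counter}

Consider the family of smooth projective curves of genus $4$
\[
 X_t:\quad w^5=z(z-1)(z-t).
\]
Then $H=H^1(X_t,\Q)$ is a vector space of dimension $2$ over $E=\Q(e^{2\pi i/5})$, and the polarization comes from a skew-Hermitian form $h$ over $E$. The holomorphic $1$-forms have the basis
\[
 dz/w^2,\quad dz/w^3,\quad dz/w^4,\quad z\,dz/w^4 .
\]
The last two forms span one of the four eigenspaces of $E$ on $H\otimes\C$, which we call $H_+$. So $H_+$ is a flat subbundle of type $(1,0)$, and its conjugate $H_-$ is of type $(0,1)$.

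The determinants over $E$ of the monodromy transformations are algebraic integers all of whose conjugates have absolute value $1$. So they are roots of unity. After a finite \'etale base change, the monodromy group $\Gamma_0$ acts through $SL_2(E)$.

\begin{Lemma}\label{faltings}
\begin{enumerate}
\item Every subgroup of finite index in $\Gamma_0$ is Zariski dense in $SL_2$ on each eigenspace, and is dense in $SU(2)$ on $H_+$.
\item There is a $\Q$-linear automorphism $b$ of $H$ which commutes with $\Gamma_0$ and which is a morphism of Hodge structures for no $t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A curve of genus $4$ has finitely many automorphisms, so the family is not isotrivial. By the Torelli theorem its monodromy is infinite. The identity component of the Zariski closure of the monodromy is semisimple \cite[4.2.9]{De}, and the four eigenspaces are Galois conjugate. So the Zariski closure is $SL_2$ on each of them. On $H_+$ the invariant Hermitian form is definite, and a Zariski dense subgroup of $SU(2)$ is dense.

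(2) Let $\delta$ be a nonzero alternating $E$-bilinear form on $H$ and define $b$ by $h(u,bv)=\delta(u,v)$. Both forms are invariant, so $b$ commutes with $\Gamma_0$. It is $E$-antilinear, so it maps $H_+$ onto $H_-$.
\end{proof}

Let $X'_t$ be the curve $w^5=z^2(z-1)(z-t)$. After adjoining $t^{1/5}$, the substitution $z\mapsto t/z$ lifts to an isomorphism $X'_t\cong X_t$. Let $\hat X$ be the normalization of $X_t\times_{\BP^1}X'_t$. It is a connected Galois covering of $\BP^1$ with group $(\Z/5)^2$, branched over $0,1,t,\infty$. Its cohomology $H^1(\hat X,\Q)$ contains $H\oplus H$ as a sub-variation of Hodge structure.

We add a fifth marked point on $\BP^1$. Let $P$ run over the points of $\hat X$ above the five marked points, and let $e_P\in\{1,5\}$ be the ramification index. Take rational numbers $\epsilon_P$ with $\sum\epsilon_P=0$. The direct image of a rank one logarithmic connection with residues $\epsilon_P$ has rank $25$ and exponents
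\[
 \blambda=\bigl((\epsilon_P+j)/e_P\bigr)_{P,\ 0\leq j<e_P}.
\]
We can choose $(\epsilon_P)$ so that $\blambda$ is generic. The condition on differences clearly holds for a general choice. A partial sum of exponents is congruent to $\sum m_P\epsilon_P/e_P$ modulo $\frac15\Z$, where $0\leq m_P\leq e_P$. This function is nonconstant on the hyperplane $\sum\epsilon_P=0$ unless all the ratios $m_P/e_P$ are equal. Since $e_P=1$ over the fifth point, that happens only for the empty sum and the full sum.

Fix a rank one connection $\chi_0$ with residues $\epsilon_P$ and finite monodromy. Let $\Pic^\natural$ be the algebraic group of rank one holomorphic connections on $\hat X$. It is an extension of $\Pic^0(\hat X)$ by the vector group $H^0(\hat X,\Omega^1)$. As complex Lie groups,
\[
 \Pic^\natural\cong H^1(\hat X,\C)/H^1(\hat X,\Z)\cong H^1(\hat X,\C^\times).
\]
Let $\iota(\chi)$ be the direct image of $\chi_0\otimes\chi$. Then $\iota$ is algebraic both as a map $\Pic^\natural\to M_s$ and as a map $H^1(\hat X,\C^\times)\to R$. Its fibers are finite, because the pull-back of the local system $\iota(\chi)$ is the sum of the Galois conjugates of $\chi_0\otimes\chi$. So $\iota$ preserves the dimensions of Zariski closures on both sides.

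From now on, $\Gamma_0$ denotes a subgroup of finite index in $\Gamma$ which corresponds to a covering of $T$ over which all these data are defined, and which fixes $\chi_0$. Then $\iota$ is $\Gamma_0$-equivariant. A $\Gamma$-orbit is a finite union of translates of a $\Gamma_0$-orbit.

\medskip
\noindent
{\bf Proof of Theorem \ref{examples}.}
(1) Let $L\subset H\oplus H$ be the graph of $b$. It is a $\Gamma_0$-invariant rational subspace of dimension $8$, so it defines an invariant compact torus $S\subset H^1(\hat X,U(1))$. By Lemma \ref{faltings} (1), no nontrivial character of $S$ has a finite orbit. So $\Gamma_0$ is ergodic on $S$, and some $\chi\in S$ has a dense orbit. The representation $\rho=\iota(\chi)$ is unitary. The Zariski closure of $S$ in $H^1(\hat X,\C^\times)$ is a torus of dimension $8$, so $\dim W(\rho)=8$.

For any $s$, let $G$ be the Zariski closure of $S$ in $\Pic^\natural$. It is a connected algebraic subgroup. Its image in $\Pic^0(\hat X)$ is an abelian subvariety, which corresponds to a rational Hodge substructure $L'\supset L$. By Lemma \ref{faltings} (2), $L'\neq L$. The group $G$ is an extension of this abelian variety by a vector group, so its fundamental group is the lattice of $L'$. Hence the Lie algebra of $G$ contains $L'\otimes\C$, and $\dim G>8$.

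Thus for every $s$ the Zariski closure of $\Gamma\rho$ in $M_s$ has dimension greater than $8$. So $\trdeg y>8$, and $\RH_s^{-1}(W(\rho))$ is not algebraic.

(2) Take $0\neq v\in H_+$ in the first copy of $H$, let $\chi$ be its image in $\Pic^\natural$, and put $\rho=\iota(\chi)$. By Lemma \ref{faltings} (1), $\Gamma_0v$ is dense in a real $3$-sphere in $H_+\cong\C^2$. So a closed analytic subset of $\Pic^\natural$ containing $\Gamma_0\chi$ contains the image of $H_+$.

For every $s$, this image is an algebraic plane in the vector group $H^0(\hat X,\Omega^1)$. Theorem \ref{density} gives $\trdeg y=2$. On the other hand, its Zariski closure in $H^1(\hat X,\C^\times)$ is the subtorus attached to the smallest rational subspace whose complexification contains $H_+$. That complexification contains all the Galois conjugates of $H_+$, so the subspace is $H$. Hence $\dim W(\rho)=8$.
\hfill$\square$

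\end{document}
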